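# Hénon maps with infinitely many strange attractors

Claude

*Autonomous unpublished manuscript*

**Abstract.** For Lebesgue almost every Jacobian $b\in(-1,1)$, some real quadratic Hénon map of Jacobian $b$ has infinitely many pairwise disjoint strange attractors, each supporting an SRB measure. For every $k$, the Hénon maps with at least $k$ such attractors have positive Lebesgue measure. Both results follow from a theorem about a prescribed two-parameter unfolding of a dissipative homoclinic tangency.

## 1. Introduction

An *SRB measure* of a surface diffeomorphism $f$ is, in this paper, a compactly supported ergodic probability measure with one positive and one negative Lyapunov exponent, whose conditional measures on unstable manifolds are absolutely continuous. A compact invariant set $\Lambda$ is a *strange attractor* if:

* its basin $\{z:\operatorname{dist}(f^jz,\Lambda)\to0\}$ has nonempty interior;
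* some $z\in\Lambda$ has a dense forward orbit in $\Lambda$ and satisfies $\|Df^j(z)\|\ge e^{cj}$ for some $c>0$ and all $j\ge0$;
* $\Lambda$ is the support of an SRB measure and is the closure of the unstable manifold of a periodic orbit.

The first two conditions are the usual definition [MV, C, BR]. The third is an additional requirement. We write the Hénon family as
$$H_{a,b}(x,y)=(x^2-a-by,\;x).$$
Its Jacobian is $b$. For $a\neq0$ it is affinely conjugate to $(1-ax^2+y,-bx)$.

### Previous results

Generic unfoldings of dissipative homoclinic tangencies contain maps with infinitely many sinks [N, R]. They also contain a positive measure set of maps with a strange attractor [BC, MV, BY, Be1]. These attractors are not robust, so Newhouse's argument does not produce infinitely many of them.

Colli [C] obtained infinitely many strange attractors by successive $C^\infty$ perturbations, and Leal [L] extended this to higher dimensions. Colli asked whether the phenomenon can occur for a positive measure set of parameters in a finite-parameter family. Pumariño and Rodríguez [PR] constructed a special family where it does. Barrientos and Rojas [BR] proved it for generic families in certain open sets of families, in dimension at least three. These methods construct or perturb the family, and do not apply to a family given in advance.

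Within the Hénon family, the best result I know is that of Benedicks and Palmisano [BP]: **two** strange attractors coexist for a positive measure set of parameters with very small Jacobian. Palmisano [Pa] obtained one strange attractor together with a period doubling attractor and finitely many sinks. Benedicks, Martens and Palmisano [BMP] obtained one strange attractor together with infinitely many sinks in a three-parameter quadratic family. To my knowledge, the existence of a Hénon map with three strange attractors had not been proved.

### New results

Let $a=a_{\rm tgc}(b)$ be the boundary of the horseshoe locus (see §7).

**Theorem A.**

1. For almost every $b\in(-1,1)$, every neighbourhood of $a_{\rm tgc}(b)$ contains a value $a$ for which $H_{a,b}$ has infinitely many pairwise disjoint strange attractors. In particular, such parameters $(a,b)$ form a set of Hausdorff dimension at least one.
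2. For almost every $b\in(-1,1)$ and every $k$, the map $H_{a,b}$ has at least $k$ pairwise disjoint strange attractors for a positive measure set of $a$. For every $k$, this also holds for a set of $(a,b)$ of positive area.
3. For every compact interval $I\subset(-1,1)\setminus\{0\}$ and every $\varepsilon>0$, there is a $C^\infty$ function $\gamma$ on $I$ such that $H_{\gamma(b),b}$ has infinitely many pairwise disjoint strange attractors for all $b\in I$ outside a set of measure less than $\varepsilon$.

Thus the positive measure phenomenon in Colli's question occurs along a smooth curve of quadratic Hénon maps.

For the general statement, let $f_{a,t}$ be a $C^\infty$ two-parameter family of diffeomorphisms of a surface. A *saddle* is a periodic orbit with multipliers $0<|\lambda|<1<|\sigma|$. We use the same letter for its continuation. Its *modulus* is
$$\theta=\frac{\log|\sigma|}{\log(1/|\lambda|)}.$$

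Near a tangency between $W^u(O)$ and $W^s(O')$, write the two curves as graphs in a chart, and let $g(x,a,t)$ be their difference. The tangency $g=g_x=0$ is *nondegenerate* if $g_{xx}\neq0$ and $g_a\ne0$. It then continues along a $C^\infty$ curve $a=\tau(t)$. Such a function $\tau$, on a compact interval, is a *tangency arc*. It is a *homoclinic arc of $O$* if $O'=O$.

**Theorem B.** Let $\tau:I\to\mathbb R$ be a homoclinic arc of a saddle with $|\lambda\sigma|<1$. Suppose that, along the graph of $\tau$, for almost every $t$ the modulus is irrational and $\frac{d}{dt}(\lambda\sigma)\ne0$.

1. For all $r$ and $\varepsilon>0$ there is a $C^\infty$ function $\gamma$ with $\|\gamma-\tau\|_{C^r}<\varepsilon$ such that $f_{\gamma(t),t}$ has infinitely many pairwise disjoint strange attractors for all $t\in I$ outside a set of measure less than $\varepsilon$.
2. For almost every $t\in I$, every neighbourhood of $\tau(t)$ contains a value $a$ with infinitely many such attractors and, for each $k$, a positive measure set of values with at least $k$. For each $k$, there is a set of $(a,t)$ of positive area with at least $k$.

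The curve $\gamma$ is not generic, so there is no conflict with Palis' conjecture on the finiteness of attractors.

### The idea

We use the capturing idea of [BP]. While one fold of the unstable manifold produces an attractor, a nearby leaf supplies a second fold. This creates a new tangency inside the parameter window of the attractor. As in [BMP], the variation of the modulus moves the second fold relative to the first.

The new point is to choose the leaf at distance comparable to $\sigma^{-2n}$, the width of the $n$-th window. The new tangency arcs then form a sawtooth, with teeth of length about $1/n$ and exponentially small height. Hence the sawtooth can be smoothed into a curve $C^r$-close to the old arc. Along each tooth the return map is a Hénon-like family with a genuinely varying parameter.

Most points of the new curve therefore carry both a strange attractor and a homoclinic tangency, and the construction can be repeated. We select parameters only on the limit curve, so no individual attractor has to survive a perturbation. Piecewise renormalization along a family is also used in [BR], where it is achieved by perturbing the maps.

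## 2. Preliminaries

We write $|E|$ for Lebesgue measure and use the following known results.

**(T1) Berger's theorem** [Be1, Main Theorem]. For every $\eta>0$ there are $\delta>0$ and $0<\zeta<1$ with the following property. If $B:\mathbb R^3\to\mathbb R^2$ has $C^2$ norm less than $\zeta$, then
$$(x,y)\mapsto(x^2+A,0)+B(x,y,A)$$
has an ergodic, hyperbolic SRB measure for all $A\in[-2,-2+\delta]$ outside a set of measure less than $\eta\delta$.

Since $\delta$ is bounded a priori and $\eta$ is arbitrary, we may also require $\delta$ to be smaller than any prescribed constant.

**(T2) Linearization with parameters** [T, IY]. Suppose a saddle has irrational modulus at some parameter. For each finite $R$, it is linearizable at all nearby parameters, by charts that are $C^R$ jointly in the point and the parameter.

**(T3) Invariant manifolds with parameters** [HPS, PT, Be2]. The local invariant manifolds of a hyperbolic periodic point vary continuously in $C^q$, jointly in the point and the parameter, when the family varies in $C^{q+1}$. The maps need not be invertible. For $C^\infty$ families of diffeomorphisms, the inclination lemma holds in every $C^q$, jointly in the point and the parameter.

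**(T4) Pesin theory** [LY, K]. An ergodic measure with exponents $\chi^-<0<\chi^+$ is SRB if and only if its entropy is $\chi^+$. In that case its support contains $W^u(z)$ for almost every $z$. There is also a saddle $P$, contained in a horseshoe, such that for a positive measure set of $z$, $W^s(P)$ meets $W^u(z)$ transversally and $W^u(P)$ meets $W^s(z)$ transversally.

**Lemma 1.** Let $T=f^K$. Suppose that a closed square $\mathcal B$ and its image $T(\mathcal B)$ lie in one rectangular chart, in which $|\det DT|\le1/2$ on $\mathcal B$. If $T$ has an SRB measure $\nu$ with support $S\subset\operatorname{int}\mathcal B$, then $\Lambda=\bigcup_{0\le i<K}f^i(S)$ is a strange attractor of $f$.

*Proof.* The average of the measures $f^i_*\nu$ is an SRB measure of $f$ with support $\Lambda$. Take a typical point $z$ and $0<c<\chi^+$. Choose $j\ge0$ minimizing $\log\|Df^j|E^u(z)\|-cj$. Then $f^jz$ has a dense forward orbit in $\Lambda$ and the required derivative growth.

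Apply (T4) to $T$ and $\nu$, choosing $z$ with $\omega$-limit set $S$ and $W^u(z)\subset S$. The inclination lemma gives $W^u(P)\subset S$. Since $W^u(P)$ meets $W^s(z)$, we get $S=\overline{W^u(P)}$.

For the basin we use the classical area argument [BC, PT]. A homoclinic point gives a Jordan curve $C$ contained in the union of compact arcs of $W^u(P)$ and $W^s(P)$. Its forward iterates approach $S$ uniformly. Replacing $C$ by an iterate, we may assume $T^j(C)\subset\mathcal B$ for all $j\ge0$.

Let $\Delta$ be the open disc bounded by $C$. By induction, $T^j(\Delta)$ is the disc bounded by $T^j(C)$ and lies in $\mathcal B$. Its area is $O(2^{-j})$, so each of its points is within $O(2^{-j/2})$ of $T^j(C)$. Thus $\Delta$ lies in the basin. ∎

Fix an arbitrary integer $r\ge2$. An *$\varepsilon$-modification* of a smooth function $\tau:I\to\mathbb R$ consists of:

* a $C^\infty$ function $\tilde\tau$, equal to $\tau$ near $\partial I$, with $\|\tilde\tau-\tau\|_{C^r}<\varepsilon$;
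* finitely many disjoint compact intervals in $I$, whose complement has measure less than $\varepsilon$.

The restrictions of $\tilde\tau$ to these intervals are its *pieces*. We use three elementary observations.

* Modifying the pieces again, with small enough tolerance, gives another $\varepsilon$-modification of $\tau$.
* To construct modifications for every $\varepsilon$, it suffices to do so on all sufficiently short intervals about almost every point. This follows from Vitali's covering theorem.
* If arcs $\tau_j$ converge to $\tau$ in $C^r$, then $\tau+\psi(\tau_j-\tau)$, for a suitable fixed cutoff $\psi$ and large $j$, is an $\varepsilon$-modification whose piece is a restriction of $\tau_j$.

**Lemma 2.** Let $\tau$ be a tangency arc between $W^u(O)$ and $W^s(O')$. Suppose that $W^u(O')$ meets $W^s(O)$ transversally at each parameter of its graph. Then for every $\varepsilon$, $\tau$ has an $\varepsilon$-modification whose pieces are homoclinic arcs of $O$.

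*Proof.* Work over a short interval on which one transverse intersection persists. By (T3), pieces of $W^s(O)$ converge in $C^{r+2}$, with parameters, to the piece of $W^s(O')$ containing the tangency. The implicit function theorem, applied to $g=g_x=0$, gives homoclinic arcs converging to $\tau$ in $C^r$. ∎

## 3. Rescaling

We need the standard rescaling [PT], with control of the derivatives in $t$.

Let $\tau$ be a homoclinic arc of a saddle $O$ with $|\lambda\sigma|<1$. Let $J$ be a sufficiently short interval about a point where the modulus is irrational. Choose $p\in O$ and put $L=f^{2\operatorname{per}(p)}$. In the formulas of §§3–5, $\lambda$ and $\sigma$ denote the multipliers of $L$. They are positive, and the modulus is unchanged.

By (T2), with $R$ large in terms of $r$, we may assume
$$L(x,y)=(\lambda x,\sigma y)\quad\text{on }[-2,2]^2.$$
An iterate $G=f^N$ carries a point of the tangency orbit on the $y$-axis to one on the $x$-axis. After rescaling the axes, with factors depending on the parameter,
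$$G(x,1+v)=\bigl(1+xE_1+vE_2,\;\;\mu+x(c+xE_3+vE_4)+dv^2(1+vE_5)\bigr).\tag{1}$$
Here $\mu,c,d$ are functions of the parameters, and the $E_i$ depend also on $x,v$. We have $c\ne0$ because $G$ is a diffeomorphism. Nondegeneracy gives $d\neq0$ and $\partial_a\mu\ne0$.

We use $(\mu,t)$ as parameters, so that the arc is $\mu=0$. The subscript $0$ on $\lambda,\sigma,c,d$ means evaluation at $(0,t)$.

Call a sequence of functions *negligible* if its $C^{r+3}$ norm is exponentially small in $n$. The $n$-th power of a smooth function with values in a compact subset of $(0,1)$ is negligible. Multiplication by functions of polynomially growing norm preserves negligibility.

Put $F_n(\mu,t)=\sigma^{-n}-c\lambda^n$. The contraction principle and implicit differentiation give a negligible solution $\mu_n(t)$ of $\mu=F_n(\mu,t)$. Introduce variables $A,X,Y$ by
$$\mu=\mu_n(t)+\frac{A}{d_0\sigma_0^{2n}},\qquad v=\frac{X}{d\sigma^n},\qquad x=\lambda^n+\frac{Y}{cd\sigma^{2n}}.\tag{2}$$
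Write $a=\alpha_n(A,t)$ for the corresponding original parameter. For $A\in[-3,-1]$ and $t\in J$,
$$\partial_A\alpha_n\neq0,\qquad \alpha_n(A,t)-\tau(t)\ \text{ is negligible}.\tag{3}$$

**Lemma 3.** In the variables (2), the return map $L^n\circ G$ is
$$\Phi_n(X,Y;A,t)=(X^2+A+Y,\;0)+\text{negligible}$$
on $[-4,4]^2\times[-3,-1]\times J$. Moreover $\det D\Phi_n=(\lambda\sigma)^n\det DG$.

*Proof.* Substitution in (1) gives
$$\bar X=d\sigma^{2n}(\mu-F_n)+Y+X^2(1+vE_5)+d(\sigma^nx)(\sigma^nxE_3+\sigma^nvE_4),$$
$$\bar Y=cd(\lambda\sigma)^n(\sigma^nxE_1+\sigma^nvE_2).$$
The functions $v$, $\sigma^nx$ and $(\lambda\sigma)^n$ are negligible, while $\sigma^nv=X/d$ has bounded norm. Furthermore,
$$d\sigma^{2n}(\mu-F_n)=A\,\frac d{d_0}\Bigl(\frac\sigma{\sigma_0}\Bigr)^{2n}\Bigl(1-\int_0^1\partial_\mu F_n\bigl(\mu_n+s(\mu-\mu_n),t\bigr)\,ds\Bigr).$$
Since $\mu$ is negligible, so are $d/d_0-1$ and $2n\log(\sigma/\sigma_0)$. The integral is negligible too. Thus the last expression is $A$ plus a negligible function. The determinant formula holds because (2) is affine in $(X,Y)$. ∎

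Let $Q_A(X)=X^2+A$, and put
$$\beta(A)=\tfrac12\bigl(1+\sqrt{1-4A}\bigr),\qquad h(A)=-\beta(A)-A.$$
Then $\beta(A)$ is a fixed point of $Q_A$, $h(-2)=0$ and $h'(-2)=-2/3$.

**Lemma 4.** There is $\delta_0>0$ such that the following holds for large $n$, $|A+2|\le\delta_0$ and $t\in J$. The error terms tend to zero in $C^{r+2}$ as functions of $(X,A,t)$.

1. $\Phi_n$ has a saddle fixed point $q_n=(\beta(A),0)+o(1)$. Its stable manifold contains a graph
$$Y=h(A)-X^2+o(1),\qquad|X|\le\delta_0.\tag{4}$$
2. $\Phi_n$ has a saddle $P_n$ of period two, with unstable multiplier $4(1+A)+o(1)$. Its unstable manifold contains a graph $Y=o(1)$ over $|X|\le\delta_0$.
3. $W^s(P_n)$ has transverse intersections with both $W^u(q_n)$ and $W^u(P_n)\setminus P_n$.

*Proof.* Consider the limit map $(X^2+A+Y,0)$. It acts on the $X$-axis as $Q_A$. The fixed point $\beta(A)$ and the two-cycle $P$ of $Q_A$ give hyperbolic orbits, with multipliers $(0,2\beta)$ and $(0,4(1+A))$. Their local unstable manifolds lie in the axis, and their local stable manifolds are transverse to it.

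The orbit $0\mapsto-2\mapsto2$ of $Q_{-2}$ shows that, near the origin, the second preimage of $W^s_{\rm loc}(\beta,0)$ is $X^2+A+Y=-\beta(A)$. This is a regular preimage because $Q_A'(-\beta)\ne0$. Statement 1 follows from (T3) and the implicit function theorem.

At $A=-2$, the inverse branches $\pm\sqrt{X+2}$ map $(-2,2)$ into $(-2,2)\setminus\{0\}$. They contract by $1/2$ in the coordinate $\arccos(X/2)$. So every point of $(-2,2)$ has a sequence of noncritical preimages converging to $\beta=2$, and another converging to $P$. Iterating the local unstable manifolds finitely many times, we find that both $W^u(q_n)$ and $W^u(P_n)$ contain graphs converging to a segment of the axis about any given point of $(-2,2)$. This remains true for $A$ near $-2$.

Taking the point $0$ proves statement 2. For statement 3, take the point $-X_*$, where $X_*\in P$. It does not belong to $P$. Near it, the limiting stable manifold of $P$ contains $X^2+A+Y=Q_A(X_*)$, which is transverse to the axis. ∎

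We take $\delta_0$ small enough that $1/2\le-h'\le1$ and $\beta\ge7/4$ for $|A+2|\le\delta_0$.

## 4. Good arcs

A homoclinic arc of a saddle is *good* if, along its graph:

* **(G1)** both multipliers of the saddle are negative, and it has a transverse homoclinic point;
* **(G2)** $\theta<1/2$, that is, $|\lambda|\sigma^2<1$;
* **(G3)** $d\theta/dt\ne0$.

These conditions are open with respect to the $C^1$ topology on the arc.

**Proposition 5.** Under the hypotheses of Theorem B, for every $\varepsilon$ the arc $\tau$ has an $\varepsilon$-modification whose pieces are good arcs.

*Proof.* It suffices to work on an interval $J$ as in §3 on which $(\log\lambda_0\sigma_0)'\neq0$.

By Lemma 4 and $h'(-2)\ne0$, the manifolds $W^u(P_n)$ and $W^s(q_n)$ have a nondegenerate tangency along a curve $A=A_n(t)$, where $A_n\to-2$ in $C^r$. By (3), the arcs $\tau_n(t)=\alpha_n(A_n(t),t)$ converge to $\tau$ in $C^r$.

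Let $\lambda_*,\sigma_*$ be the multipliers of $\Phi_n^2$ at $P_n$ along $\tau_n$. Then $\sigma_*\to-4$ in $C^1$. The determinant formula in Lemma 3 gives $\lambda_*\sigma_*>0$ and
$$\log(\lambda_*\sigma_*)=2n\log(\lambda_0\sigma_0)+O(1)\quad\text{in }C^1.$$
Thus both multipliers are negative and $\lambda_*\to0$. Also
$$\frac d{dt}\,\frac{\log|\lambda_*|}{\log|\sigma_*|}=\frac{2n}{\log4}\bigl((\log\lambda_0\sigma_0)'+o(1)\bigr)\neq0.$$
Together with Lemma 4(3), this gives (G1)–(G3) for $P_n$. They also hold for the $f$-orbit of $P_n$, since $\lambda_*,\sigma_*$ are a common power of its multipliers.

Cut off $\tau_n-\tau$ near $\partial J$. Then apply Lemma 2 to the $f$-orbits $O$ of $P_n$ and $O'$ of $q_n$. Its hypothesis holds by Lemma 4(3). ∎

## 5. Capturing a second fold

Fix a Riemannian metric on the surface. An invariant set $\Lambda$ has *depth in $(\rho',\rho)$* with respect to a saddle $O$ if
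$$\rho'<\inf_{j\ge0}\operatorname{dist}(f^jz,O)<\rho\qquad\text{for all }z\in\Lambda.$$
Sets with depths in disjoint intervals are disjoint.

**Proposition 6.** Let $\tau:I\to\mathbb R$ be a good arc of $O$, and let $\varepsilon,\rho>0$. There are an $\varepsilon$-modification $\tilde\tau$ whose pieces are good arcs of $O$, a number $\rho'\in(0,\rho)$, a Suslin set $Z\subset\mathbb R\times I$, and a $C^2$-neighbourhood $\mathcal U$ of $\tilde\tau$, such that:

1. for $(a,t)\in Z$, the map $f_{a,t}$ has a strange attractor of depth in $(\rho',\rho)$;
2. for every $\gamma\in\mathcal U$, we have $|\{t\in I:(\gamma(t),t)\notin Z\}|<\varepsilon$.

*Proof.* By (G3), the modulus is irrational except at countably many points. So it suffices to work on a short interval $J$ as in §3.

By (G1), there are transverse homoclinic points on both branches of both local invariant manifolds of $p$. Consequently, for $J$ short and $\mu$ small:

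* $W^u(O)$ contains a graph $x=\varphi(y,\mu,t)$ near $y=0$ with
$$k(t):=c_0d_0\,\varphi(0,0,t)<0;$$
* $W^s(O)$ contains a graph $y=\chi(x,\mu,t)$ near $x=0$ with $d_0\,\chi(0,0,t)>0$.

Put $\ell=-\log\lambda_0$ and $c_1=\frac14\min_J\lambda_0\ell$. Choose $\eta\in(0,1/2)$ with
$$\eta\,(1+1/c_1)\,|J|<\varepsilon/2.\tag{5}$$
Take $\delta\le\delta_0/2$ and $\zeta$ from (T1), and put $s=-h(-2+\delta)$. Note that $s\ge\delta/2$. These constants are fixed before $n$ is chosen.

**Step 1. For large $n$, $W^u(q_n)$ meets $W^s(O)$ transversally whenever $|A+2|\le\delta_0$ and $t\in J$.**

Use the coordinates $(x,w)$, where $w=dv=\sigma^{-n}X$. The coordinate $w_*$ of $q_n$ satisfies $\sigma^nw_*\ge3/2$. For a small constant $\delta_1$, consider graphs $x=\xi(w)$ starting at $q_n$, defined on intervals $[w_*,w_1]$ with $w_1\le\delta_1$, and satisfying
$$|\xi|,\ |\xi'|\le\delta_1\sigma^{-n}.\tag{6}$$
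A short piece of $W^u(q_n)$ is such a graph, by (2) and because its slope in $(X,Y)$ is $o(1)$.

Let $(\bar x,\bar w)$ denote the image under $L^n\circ G$. Along such a graph, (1) gives
$$\frac{d\bar w}{dw}=\sigma^n\bigl(2w+O(w^2)+O(|\xi|+|\xi'|)\bigr)=\sigma^nw\,(2+O(\delta_1))\ge2.$$
It also gives $|\bar x|+|d\bar x/dw|=O(\lambda^n)=o(\sigma^{-n})$. The image is therefore a graph satisfying (6) over an interval at least twice as long. Iterating and truncating, we find that $W^u(q_n)$ contains a graph satisfying (6) over all of $[w_*,\delta_1]$.

At $\mu=0$, the segment $\{x=0,\ 0<w<\delta_1\}$ meets $W^s(O)$ transversally. Indeed, $W^s(O)$ contains the curves $y=\sigma^{-j}\chi(\lambda^jx)$. The $G$-image of the segment meets such a curve where
$$dv^2(1+vE_5)=\sigma^{-j}\chi\bigl(\lambda^j(1+vE_2)\bigr).$$
By the choice of the sign of $\chi$, for large $j$ this equation has solutions of both signs, with $|v|\asymp\sigma^{-j/2}$. There the derivative of the left side has size $\sigma^{-j/2}$, and that of the right side is $O(\sigma^{-j})$. So the intersections are transverse.

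Fix one such $j$ for all $t\in J$. As $n\to\infty$, we have $\mu\to0$, and our graph converges to the segment in $C^1$, uniformly in the parameters. This proves Step 1.

**Step 2. The teeth.**

Define
$$u_n(t)=2n\theta(t)+\frac{\log(|k(t)|/s)}{\ell(t)}.$$
By (G3), $u_n/n$ converges in $C^{r+3}$ to a diffeomorphism onto an interval. For integers $m$ with $[m-1,m]\subset u_n(J)$, put $J_m=u_n^{-1}([m-1,m])$. Then $m\asymp n$ and $|J_m|\asymp1/n$. These intervals cover $J$ up to length $O(1/n)$. All estimates below are uniform in $m$.

On $J_m$ use the coordinate $u=m-u_n(t)\in[0,1]$. The derivatives of $t$ with respect to $u$, of orders $1$ to $r+3$, are $O(1/n)$. Also $|du/dt|=(1+o(1))/|J_m|$. Since $\sigma_0=\lambda_0^{-\theta}$,
$$|k|\,\sigma_0^{2n}\lambda_0^m=s\lambda_0^u.\tag{7}$$

The manifold $W^u(O)$ contains the leaf $x=\lambda^m\varphi(\sigma^{-m}y)$. In the variables (2), this leaf is
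$$Y=cd\,\sigma^{2n}\lambda^m\varphi\bigl(\sigma^{-m}(1+v),\mu,t\bigr)-cd\,(\lambda\sigma^2)^n.$$
The last term is negligible by (G2). The first is $k\sigma_0^{2n}\lambda_0^m(1+\text{negligible})$, because $\mu$ and $\sigma^{-m}$ are negligible and $m=O(n)$. Let $\bar\lambda$ be the value of $\lambda_0$ at the midpoint of $J_m$. By (7), the leaf is
$$Y=-s\bar\lambda^u+o(1)\quad\text{in }C^{r+2},\text{ as a function of }(X,A,u).\tag{8}$$

Compare (8) with (4). By the implicit function theorem, $W^u(O)$ and $W^s(q_n)$ have a nondegenerate tangency along a curve
$$A=A_m(u)=h^{-1}(-s\bar\lambda^u)+o(1)\quad\text{in }C^r([0,1]).\tag{9}$$
In the original parameters this is a tangency arc $\tau_m(t)=\alpha_n(A_m(u(t)),t)$ on $J_m$. The $C^r$ norm of $t\mapsto A_m(u(t))$ is $O(n^r)$. Hence, by (3), $\|\tau_m-\tau\|_{C^r(J_m)}$ is exponentially small in $n$.

Let $J_m'\subset J_m$ be the concentric closed interval of length $(1-\eta)|J_m|$. Take smooth cutoffs $\psi_m$, supported in the interior of $J_m$ and equal to $1$ on $J_m'$, with $C^r$ norm $O(n^r)$. Put
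$$\hat\tau=\tau+\sum_m\psi_m\,(\tau_m-\tau).$$
Then $\|\hat\tau-\tau\|_{C^r}\to0$. For large $n$, $\hat\tau$ is an $\varepsilon$-modification with pieces $\tau_m|J_m'$, and (G1)–(G3) hold for $O$ along its graph.

**Step 3. The set $Z$.**

Let $Z$ consist of the parameters $(\alpha_n(A,t),t)$, with $(A,t)\in[-3,-1]\times J$, for which $\Phi_n$ has an SRB measure supported in $[-5/2,5/2]^2$.

Consider the pairs formed by a parameter and an ergodic invariant probability on this square whose entropy is positive and equal to its top exponent. These pairs form a Borel set. By (T4), $Z$ is its projection. So $Z$ is Suslin, and both $Z$ and its preimages under curves are Lebesgue measurable.

By Lemma 3, Lemma 1 applies with $\mathcal B=[-3,3]^2$. Thus each parameter in $Z$ has a strange attractor $\Lambda$.

Every forward orbit in $\Lambda$ visits $\mathcal B$. After $G$ and $\lfloor n/2\rfloor$ iterates of $L$, it is exponentially close to $p$. For large $n$ it therefore comes within distance less than $\rho$ of $O$. On the other hand, $\Lambda$ lies in a fixed finite union of iterates of $\mathcal B$, and $\mathcal B$ is disjoint from the invariant set $O$. Once $n$ is fixed, compactness gives $\rho'>0$ with $\operatorname{dist}(\Lambda,O)>\rho'$ for all parameters in $Z$. This proves statement 1.

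**Step 4. Attractors along every nearby curve.**

For large $n$, (9) shows that the function $t\mapsto A_m(u(t))$ on $J_m'$ has three properties:

* its image lies in $(-2,-2+\delta)$, since $u\ge\eta/3$ on $J_m'$;
* its derivative has absolute value greater than $c_1\delta/|J_m|$, since $s\ge\delta/2$ and $|h'|\le1$;
* the first two derivatives of its inverse have absolute value less than $1$, since they are $O(1/n)$.

These properties are $C^2$-open. There is therefore a $C^2$-open neighbourhood $\mathcal U$ of $\hat\tau$, depending on $n$, such that every $\gamma\in\mathcal U$ has the form $\gamma(t)=\alpha_n(A(t),t)$ on each $J_m'$, where $A(t)$ has the same three properties.

Fix $\gamma$ and $m$. Put $D=A(J_m')$, so that $|D|\ge c_1\delta/2$, and let $t(A)$ be the inverse function. By Lemma 3, the one-parameter family $\Phi_n(\,\cdot\,;A,t(A))$, $A\in D$, differs from $(X^2+A+Y,0)$ by $o(1)$ in $C^2$. This bound is uniform in $\gamma$ and $m$.

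Substitute $Y=\kappa y$, where $\kappa\in(0,1)$ is a small constant depending only on $\zeta$. The family becomes
$$(X^2+A,0)+(\kappa y,0)+o(1).$$
Extend the error term from $[-3,3]^2\times D$ to $\mathbb R^3$ with $C^2$ norm $o(1)$. This can be done uniformly, since $|D|$ is bounded below. Cut off $\kappa y$ outside $[-3,3]$. For $\kappa$ small and $n$ large, the resulting perturbation $B$ has $C^2$ norm less than $\zeta$.

By (T1), the extended map has an SRB measure for all $A\in D$ outside a set of measure less than $\eta\delta$. Every invariant probability of this map is supported in $\{|X|\le5/2,\ |y|\le1\}$. Indeed, $|B|<1$, and $|X|\ge5/2$ implies $\bar X\ge X^2-3\ge|X|+1/2$. The two maps agree near this rectangle, so the measure is an SRB measure of $\Phi_n$.

It follows that
$$|\{t\in J_m':(\gamma(t),t)\notin Z\}|\le\eta\delta\cdot\frac{|J_m|}{c_1\delta}=\frac{\eta}{c_1}|J_m|.$$
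The complement of $\bigcup J_m'$ in $J$ has measure at most $\eta|J|+O(1/n)$. By (5), statement 2 holds for large $n$. Fix such an $n$.

**Step 5. Restoring homoclinic arcs.**

By Step 1, Lemma 2 applies to each piece of $\hat\tau$. Apply it with tolerance so small that the result $\tilde\tau$ is an $\varepsilon$-modification of $\tau$, belongs to $\mathcal U$, and retains (G1)–(G3). Its pieces are good arcs of $O$. ∎

## 6. Proof of Theorem B

We may assume $r\ge2$ and $\varepsilon<|I|$. By Proposition 5, take an $\varepsilon/2$-modification $\gamma_0$ of $\tau$ with good pieces. Let $K_0$ be the union of their domains. Over each component of $K_0$, depth is measured with respect to the saddle of that piece. Put $\rho_0=1$.

For $j\ge1$, apply Proposition 6 to each of the finitely many pieces of $\gamma_{j-1}$. Use $r+j$ in place of $r$, take $\rho=\rho_{j-1}$, and choose the tolerance sufficiently small. We obtain a smooth function $\gamma_j$ with good pieces over a set $K_j\subset K_{j-1}$, a Suslin set $Z_j$, and numbers $e_j>0$ and $0<\rho_j<\rho_{j-1}$, such that:

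* **(a)** $\|\gamma_j-\gamma_{j-1}\|_{C^{r+j}}<2^{-j-1}\min(\varepsilon,e_1,\dots,e_{j-1})$;
* **(b)** $|K_{j-1}\setminus K_j|<2^{-j-2}\varepsilon$;
* **(c)** if $\|\gamma-\gamma_j\|_{C^2}\le2e_j$, then $|\{t\in K_{j-1}:(\gamma(t),t)\notin Z_j\}|<2^{-j-2}\varepsilon$;
* **(d)** every parameter in $Z_j$ has a strange attractor of depth in $(\rho_j,\rho_{j-1})$.

By (a), $\gamma_j$ converges in $C^\infty$ to a function $\gamma$ with $\|\gamma-\tau\|_{C^r}<\varepsilon$ and $\|\gamma-\gamma_j\|_{C^2}\le e_j$ for all $j\geq 1$. Thus (c) applies to $\gamma$ at every level. Together with (b), it gives
$$\Bigl|\Bigl\{t\in I:(\gamma(t),t)\notin\bigcap_{j\ge1}Z_j\Bigr\}\Bigr|<\frac\varepsilon2+2\sum_{j\ge1}2^{-j-2}\varepsilon=\varepsilon.$$
By (d), every parameter in $\bigcap_j Z_j$ has infinitely many pairwise disjoint strange attractors. This proves statement 1. Letting $\varepsilon\to0$ gives the first assertion of statement 2.

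Now fix $k$. Put $Z^k=Z_1\cap\dots\cap Z_k$ and $s_k=\min(\varepsilon,e_1,\dots,e_k)$. For $0\le s\le s_k$, property (c) applies to $\gamma+s$ at all levels $j\le k$. Hence
$$|\{t\in I:(\gamma(t)+s,t)\notin Z^k\}|<\varepsilon.$$
By Fubini's theorem, $Z^k$ has positive area. Moreover, outside a set of $t$ of measure at most $\varepsilon$, the fibre of $Z^k$ has positive measure in $[\tau(t)-2\varepsilon,\tau(t)+2\varepsilon]$. Letting $\varepsilon\to0$ proves the rest of statement 2. ∎

## 7. The Hénon family

It remains to find suitable arcs over almost every $b$. We use the following results.

**(H1)** [AI, Main Theorem and §5]. There is a real analytic function $a_{\rm tgc}$ on $\mathbb R\setminus\{0\}$, tending to $2$ as $b\to0$, such that $H_{a,b}$ has entropy $\log2$ exactly when $a\ge a_{\rm tgc}(b)$. It is a hyperbolic horseshoe exactly when $a>a_{\rm tgc}(b)$. The transition is governed by two "special pieces" of $W^u(O)$ and $W^s(O')$, where $O,O'$ are fixed points, possibly equal. Near the graph of $a_{\rm tgc}$, these pieces are disjoint for $a<a_{\rm tgc}(b)$, are tangent for $a=a_{\rm tgc}(b)$, and meet twice for $a>a_{\rm tgc}(b)$.

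The proof in [AI] is computer assisted. The case $|b|<0.06$ is due to Bedford and Smillie [BS2].

**(H2)** [BLS, BS1]. If $H_{a,b}$ has entropy $\log2$, then all its periodic points are real saddles, and tangencies between their invariant manifolds are quadratic. The unstable manifold of each saddle meets the stable manifold of each saddle transversally at real nonperiodic points.

The next lemma does not require the tangency in (H1) to unfold with nonzero speed.

**Lemma 7.** For all but countably many $b_0\in(-1,1)\setminus\{0\}$ and every $\varepsilon>0$, there is a homoclinic arc over an interval about $b_0$ that satisfies the hypotheses of Theorem B, with $t=b$, and lies within distance $\varepsilon$ of $a_{\rm tgc}$.

*Proof.* Along the graph of $a_{\rm tgc}$, the modulus of either fixed point is positive and analytic in $b$. It tends to $0$ as $b\to0$, because $\lambda\sigma=b$ and $\sigma$ tends to $4$ or $-2$. So it is nonconstant on each of $(-1,0)$ and $(0,1)$. Excluding countably many $b_0$, both moduli are irrational and have nonzero derivative at $b_0$.

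Put $e=a-a_{\rm tgc}(b)$. Let $\mu(e,b)$ be the splitting function of the special pieces, that is, the critical value of their difference when they are written as graphs. In an analytic chart, $\mu$ is analytic. By (H1) it changes sign across $e=0$. Excluding countably many more $b_0$, we have near $(0,b_0)$
$$\mu=e^kU(e,b),\qquad k\text{ odd},\quad U\ne0.\tag{10}$$
This form persists, with $U$ of class $C^1$, in any sufficiently smooth chart. To see this, add a parameter that translates one of the curves. The splitting functions in the two charts then become submersions with the same zero set, so they differ by a nonvanishing factor.

Use a linearizing chart at $O'$, with multipliers $\lambda,\sigma$ and $W^s_{\rm loc}(O')=\{y=0\}$. An iterate of the special piece of $W^u(O)$ is a graph $y=g(x,e,b)$, with $g_{xx}\neq0$ and critical value $\mu$. By (H2), $W^s(O)$ contains the curves
$$y=\sigma^{-j}\chi(\lambda^jx,e,b),\qquad\chi(0,e,b)\ne0.$$
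Let $\mu_j$ be the critical value of $g-\sigma^{-j}\chi(\lambda^jx,e,b)$. The critical point moves by $O(|\sigma|^{-j})$. Therefore
$$\mu_j=\mu-\sigma^{-j}\bigl(\chi(0,e,b)+o(1)\bigr),\qquad\nabla(\mu_j-\mu)=O(j|\sigma|^{-j}).$$

Since $k$ is odd, $\mu_j(\cdot,b_0)$ has a zero $e_j\to0$, and $|e_j|^k\asymp|\sigma|^{-j}$. In particular $j|e_j|\to0$. At $(e_j,b_0)$, (10) gives
$$|\partial_e\mu_j|\asymp|\sigma|^{-j}/|e_j|,\qquad\partial_b\mu_j=O(j|\sigma|^{-j}).$$
Thus $\mu_j=0$ defines a homoclinic arc of $O$ near $b_0$. Its value and slope at $b_0$ converge to those of $a_{\rm tgc}$.

For large $j$, the modulus of $O$ therefore has nonzero derivative along this arc near $b_0$, and so is irrational almost everywhere there. Finally, $\lambda\sigma=b$ has absolute value less than $1$ and nonzero derivative. ∎

**Proof of Theorem A.** For each $i\ge1$, apply Lemma 7 with $\varepsilon=1/i$. Countably many of the resulting intervals cover almost all of $(-1,1)$. Applying Theorem B(2) to these arcs proves statements 1 and 2.

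For statement 3, use Vitali's theorem to choose finitely many disjoint compact intervals that carry such arcs and cover $I$ up to measure less than $\varepsilon/2$. Apply Theorem B(1) on each, with total exceptional measure less than $\varepsilon/2$. Join the resulting functions smoothly across the gaps. ∎
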